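\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Bo}{\mathcal{B}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\nd}{\partial_\nu}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\scp}[1]{\left\langle#1\right\rangle}
\newcommand{\set}[1]{\left\{#1\right\}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\large\bfseries STATIONARY HOT SPOTS WITHOUT ESSENTIAL SYMMETRY AND CONVEX DOMAINS WITH EQUAL HEAT CONTENT}
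\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convex conductor with unit initial temperature and zero boundary temperature has exactly one hottest point at each time. Chamberland and Siegel, refining a conjecture of Klamkin, conjectured that this point stays at rest only if the symmetries of the conductor force it to. We disprove this conjecture in every dimension $n\geq4$. The counterexamples are strictly convex, have real analytic boundary and are arbitrarily close to a ball. The same construction gives $2^{\lfloor n/4\rfloor}$ pairwise non-congruent convex domains with analytic boundary and identical heat content. The proofs write the temperature as a back-projection of its Neumann trace. This formula also shows that our examples have no direct analogue in $\R^3$. In dimensions two and three the conjecture remains open.
\end{abstract}

\section{Introduction}

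The way a body cools down carries information about its shape. For a bounded domain $\Omega\subset\R^n$ with $n\geq2$, the basic model is
\begin{equation}\label{eq:heat}
\begin{aligned}
(\partial_t-\Delta)u(x,t)&=0 &\quad&\text{for }(x,t)\in\Omega\times(0,\infty),\\
u(x,t)&=0 &&\text{for }(x,t)\in\partial\Omega\times(0,\infty),\\
u(x,0)&=1 &&\text{for }x\in\Omega.
\end{aligned}
\end{equation}
If $\Omega$ is convex, then $u(\cdot,t)$ has exactly one maximum point for each $t>0$, called the \emph{hot spot}. It is \emph{stationary} if it does not depend on $t$.

Klamkin \cite{Kla94} conjectured in 1994 that a stationary hot spot must be a center of symmetry. This fails for the equilateral triangle and the regular tetrahedron, see \cite{GulWil95,Kaw95}. More generally, call a subgroup of $O(n)$ \emph{essential} if the origin is its only common fixed point. If $\Omega$ is invariant under an essential group, then uniqueness keeps the hot spot at the origin. Chamberland and Siegel proposed the converse.

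\begin{conjecture}[\cite{ChaSie97}, see also \cite{MagSak08}]
If the origin is a stationary hot spot of a bounded convex domain $\Omega\subset\R^n$, then $\Omega$ is invariant under an essential subgroup of $O(n)$.
\end{conjecture}

The main results on this problem are due to Magnanini and Sakaguchi. From the short time behavior of $u$ they derived geometric conditions on the boundary points closest to the hot spot. These confirm the conjecture for triangles and quadrangles \cite{MagSak04}, and for pentagons and hexagons whose inscribed circle touches every side \cite{MagSak08}. Bounds for the position of a moving hot spot are given in \cite{BraMagSal11}, and \cite{Mag16} is a survey. To our knowledge, the conjecture has not been decided in any dimension $n\geq 2$.

A second inverse problem for \eqref{eq:heat} concerns the \emph{heat content}
\[
Q_\Omega(t)\coloneqq\int_\Omega u(x,t)\,dx,\qquad t>0.
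\]
In analogy with Kac's question for the spectrum, one asks whether $Q_\Omega$ determines $\Omega$ up to congruence. This is true among triangles \cite{MeyMcD17}. Relations between heat content and the Dirichlet spectrum are studied in \cite{McDMey03,Gil09,BerDryKap14}. Non-isometric Riemannian manifolds with equal heat content arise from finite coverings \cite{Gil09}. We know of no earlier example of this kind among connected Euclidean domains.

We answer both questions in the negative for all $n\geq4$. One step of our proofs resembles the method of Dreier and Haltmeier \cite{DreHal19} for the wave equation. They pair the unknown solution with a free solution in Green's second identity. This expresses interior values as a back-projection of the Neumann trace plus an explicit term that involves the indicator function of the domain. For the Laplace transform of \eqref{eq:heat}, the same pairing gives a form of the classical Green representation (Lemma~\ref{lem:bp}). We combine it with another classical fact: multiplication by the distance to the axis turns the axially symmetric Laplacian in $\R^4$ into the planar one. This reduction was used, for example, by Karp \cite{Kar92} to construct quadrature domains. The new observation is that rotations of the planar profile, which do not act on the body of revolution, still produce cancellations in the back-projection.

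The conjecture is disproved in Section~\ref{sec:hot}, and domains with equal heat content are constructed in Section~\ref{sec:content}. Section~\ref{sec:three} contains a rigidity result in $\R^3$. Examples with polygonal profile are worked out in Section~\ref{sec:examples}.

\section{Notation and auxiliary results}

\subsection{Notation}

From now on $n\geq3$. We write $\nu$ for the outward unit normal and $\sigma$ for surface measure. For a smooth function $h>-1$ on the unit sphere $\Sp^{n-1}$ we put
\[
\Omega(h)\coloneqq\set{\rho\theta\mid\theta\in\Sp^{n-1},\ 0\leq\rho<1+h(\theta)}.
\]
The boundary of $\Omega(h)$ is real analytic if $h$ is the restriction of a polynomial. As $\varepsilon\to0$, the principal curvatures of $\partial\Omega(\varepsilon h)$ tend to $1$ uniformly. Hence $\Omega(\varepsilon h)$ is strictly convex for small $\varepsilon$.

Let $\Omega$ be a bounded domain with smooth boundary and let $\lambda>0$. We denote by $w\in C^\infty(\overline\Omega)$ the solution of
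\begin{equation}\label{eq:w}
(\lambda-\Delta)w=1\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial\Omega.
\end{equation}
The dependence on $\lambda$ is suppressed. If $\varphi$ is integrable on $\Omega$ and continuous near $\partial\Omega$, we set
\[
\Bo_\Omega\varphi\coloneqq\int_{\partial\Omega}\varphi\,\nd w\,d\sigma+\int_\Omega\varphi\,dx .
\]
The decaying fundamental solution of $\lambda-\Delta$ in $\R^n$ is $G(\norm x)$, where
\[
G(\rho)\coloneqq\int_0^\infty(4\pi t)^{-n/2}e^{-\lambda t-\rho^2/(4t)}\,dt .
\]
It satisfies $G(\rho)=O(\rho^{2-n})$ and $G'(\rho)=O(\rho^{1-n})$ as $\rho\to0$.

For $n\geq4$ we write $x=(y,s,z)\in\R^3\times\R\times\R^{n-4}$, where $z$ is absent if $n=4$. Points of $\C\times\R^{n-4}\cong\R^{n-2}$ are written as $(\zeta,z)$ with $\zeta=s+ir$. The map
\[
\Pi\colon\R^n\to\C\times\R^{n-4}\colon(y,s,z)\mapsto(s+i\norm y,z)
\]
preserves the Euclidean norm. Let $R_\alpha(\zeta,z)\coloneqq(e^{i\alpha}\zeta,z)$.

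A \emph{profile} is a bounded domain $D\subset\C\times\R^{n-4}$ with smooth boundary that contains the origin and is invariant under $\zeta\mapsto\bar\zeta$. It is called \emph{$k$-fold} if $R_{2\pi/k}D=D$. Its \emph{body of revolution} is the domain $\Pi^{-1}(D)\subset\R^n$. If $D$ is a $k$-fold profile, then so is
\[
D^*\coloneqq R_{\pi/k}D,
\]
because complex conjugation maps $D^*$ to $R_{-\pi/k}D=D^*$.

For a profile $D$, let $W\in C^\infty(\overline D;\C)$ be the solution of
\begin{equation}\label{eq:W}
(\lambda-\Delta)W=\zeta\ \text{ in }D,\qquad W=0\ \text{ on }\partial D,
\end{equation}
where $\Delta$ is now the Laplacian of $\R^{n-2}$. If $\zeta\varphi$ is integrable on $D$ and $\varphi$ is continuous near $\partial D$, we set
\[
\Co_D\varphi\coloneqq\int_{\partial D}\varphi\,\nd W\,d\sigma+\int_D\varphi\,\zeta\,ds\,dr\,dz .
\]

\subsection{Auxiliary results}

We begin with two standard facts about \eqref{eq:heat}.

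\begin{lemma}\label{lem:standard}
Let $\Omega$ be a bounded convex domain.
\begin{enumerate}[label=(\alph*)]
\item For every $t>0$, the function $u(\cdot,t)$ has exactly one critical point in $\Omega$, and this is its maximum point.
\item If $\partial\Omega$ is smooth and $0\in\Omega$, then $w(0)$, $\nabla w(0)$ and $\int_\Omega w\,dx$, as functions of $\lambda$, are the Laplace transforms of the bounded continuous functions $u(0,\cdot)$, $\nabla u(0,\cdot)$ and $Q_\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $u(\cdot,t)$ is positive and real analytic in $\Omega$ and vanishes on $\partial\Omega$. By a theorem of Brascamp and Lieb \cite{BraLie76}, $\log u(\cdot,t)$ is concave. Hence every critical point is a maximum point, and these points form a convex set. If this set contained a segment, then $u(\cdot,t)$ would be constant on the whole chord through it. This contradicts the boundary condition.

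(b) The resolvent of the Dirichlet Laplacian is the Laplace transform of the heat semigroup, so $w=\int_0^\infty e^{-\lambda t}u(\cdot,t)\,dt$. We have $0\leq u\leq1$. The function $1-u$, extended by zero to $t\leq0$, solves the heat equation in $\Omega\times\R$. By interior estimates, $\nabla u$ is therefore bounded near $x=0$ uniformly in $t$, and we may differentiate under the integral sign.
\end{proof}

The next lemma recovers the three quantities in (b) from the Neumann trace of $w$. Its proof resembles the scheme of \cite[Section~3.1]{DreHal19}.

\begin{lemma}\label{lem:bp}
Let $\Omega$ be a bounded domain with smooth boundary and $0\in\Omega$. Then
\begin{equation}\label{eq:bp}
\lambda\int_\Omega w\,dx=\Bo_\Omega1,\qquad
w(0)=\Bo_\Omega\bigl(G(\norm x)\bigr),\qquad
\nabla w(0)=-\Bo_\Omega\Bigl(G'(\norm x)\frac{x}{\norm x}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
For $v\in C^2(\overline\Omega)$, Green's second identity and \eqref{eq:w} give
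\[
\int_\Omega w\,(\lambda-\Delta)v\,dx
=\int_\Omega v\,(\lambda-\Delta)w\,dx+\int_{\partial\Omega}(v\,\nd w-w\,\nd v)\,d\sigma
=\Bo_\Omega v .
\]
The choice $v=1$ proves the first formula. Now let $g\in C_c^\infty(\Omega)$, and let $v=G(\norm{\,\cdot\,})*g$ be the free solution of $(\lambda-\Delta)v=g$. By Fubini's theorem,
\[
\int_\Omega w(\xi)g(\xi)\,d\xi=\int_\Omega g(\xi)\,\Bo_\Omega\bigl(G(\norm{\xi-\cdot\,})\bigr)\,d\xi .
\]
As $g$ is arbitrary, $w(\xi)=\Bo_\Omega(G(\norm{\xi-\cdot\,}))$ for all $\xi\in\Omega$. Since $G'(\rho)=O(\rho^{1-n})$, this identity may be differentiated once under the integral sign, as for the Newtonian potential of a bounded density. Setting $\xi=0$ gives the other two formulas.
\end{proof}

For a body of revolution, $\Bo_\Omega$ can be computed on the profile.

\begin{lemma}\label{lem:profile}
Let $n\geq4$ and let $D$ be a profile. Then $\Omega=\Pi^{-1}(D)$ has smooth boundary. Suppose that $\varphi$ is real valued, even in $r$ and continuous on $\overline D\setminus\set0$, and that $\varphi(p)=O(\norm p^{1-n})$ as $p\to0$. Then
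\begin{equation}\label{eq:profile}
\Bo_\Omega(\varphi\circ\Pi)=2\pi\Im\Co_D(r\varphi).
\end{equation}
\end{lemma}

\begin{proof}
\begin{enumerate}[wide=\parindent,label=(\roman*)]
\item Choose a smooth defining function $\varrho$ of $D$. After adding its reflection we may assume that $\varrho$ is even in $r$. By Whitney's theorem \cite{Whi43}, it is then a smooth function of $(s,r^2,z)$. Thus $\varrho\circ\Pi$ is smooth. It satisfies $\norm{\nabla(\varrho\circ\Pi)}=\norm{\nabla\varrho}\circ\Pi$, so it is a defining function of $\Omega$.

We embed $\overline D$ into $\overline\Omega$ by $(s+ir,z)\mapsto(re_1,s,z)$, where $e_1=(1,0,0)$. This embedding takes the normal of $\partial D$ to the normal of $\partial\Omega$. If $F$ is even in $r$, polar coordinates in $y$ give
\begin{equation}\label{eq:polar}
\int_\Omega F\circ\Pi\,dx=2\pi\int_DF\,r^2\,ds\,dr\,dz,\qquad
\int_{\partial\Omega}F\circ\Pi\,d\sigma=2\pi\int_{\partial D}F\,r^2\,d\sigma .
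\end{equation}
The factor is $2\pi$ rather than $4\pi$ because both signs of $r$ occur in $D$.

\item By uniqueness, $w$ is invariant under orthogonal maps of $y$. Hence $w=\tilde w\circ\Pi$, where $\tilde w(s+ir,z)\coloneqq w(re_1,s,z)$ is smooth on $\overline D$ and even in $r$. For $r\neq0$ we have
\[
(\lambda-\Delta)(r\tilde w)
=r\Bigl(\lambda-\partial_r^2-\frac2r\partial_r-\partial_s^2-\Delta_z\Bigr)\tilde w=r,
\]
since the operator in parentheses is $\lambda-\Delta$ of $\R^n$ acting on invariant functions. By continuity, $(\lambda-\Delta)(r\tilde w)=r$ in all of $D$. Moreover $r\tilde w=0$ on $\partial D$. Comparison with \eqref{eq:W} shows that $r\tilde w=\Im W$. As $\tilde w$ vanishes on $\partial D$, it follows that
\begin{equation}\label{eq:traces}
r\,\nd\tilde w=\Im\nd W\quad\text{on }\partial D .
\end{equation}

\item From \eqref{eq:polar} and \eqref{eq:traces} we obtain
\[
\Bo_\Omega(\varphi\circ\Pi)
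=2\pi\int_{\partial D}r\varphi\,\Im\nd W\,d\sigma+2\pi\int_Dr\varphi\,\Im\zeta\,ds\,dr\,dz .
\]
The function $r\zeta\varphi=O(\norm p^{3-n})$ is integrable on $D\subset\R^{n-2}$, and $r\varphi$ is real. This gives \eqref{eq:profile}.\qedhere
\end{enumerate}
\end{proof}

\section{Main results}

Our examples are built from the homogeneous polynomials
\[
T_k(y,s)\coloneqq\Re\,(s+i\norm y)^k,\qquad(y,s)\in\R^3\times\R .
\]
For instance,
\[
T_4=s^4-6s^2\norm y^2+\norm y^4,\qquad T_5=s^5-10s^3\norm y^2+5s\norm y^4 .
\]
On $\Sp^3$, $T_k$ is the $k$-th Chebyshev polynomial of the coordinate $s$.

\subsection{Stationary hot spots without essential symmetry}\label{sec:hot}

Our first theorem disproves the conjecture of Chamberland and Siegel. We regard $T_k$ as a polynomial on $\R^n$ that does not depend on $z$, and we write $e_4$ for the unit vector in the direction of $s$.

\begin{theorem}\label{thm:hot}
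Let $n\geq4$ and let $k\geq5$ be odd. For all sufficiently small $\varepsilon>0$, the domain $\Omega=\Omega(\varepsilon T_k)\subset\R^n$ is strictly convex, has real analytic boundary, and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The origin is a stationary hot spot of $\Omega$.
\item Every isometry of $\R^n$ that maps $\Omega$ onto itself fixes the line $\R e_4$ pointwise.
\end{enumerate}
In particular, $\Omega$ is not invariant under any essential group.
\end{theorem}

Both this theorem and Theorem~\ref{thm:content} rest on the following cancellation.

\begin{prop}\label{prop:key}
Let $n\geq4$ and let $D$ be a $k$-fold profile with $k\geq4$. Put $\Omega=\Pi^{-1}(D)$ and $\Omega^*=\Pi^{-1}(D^*)$. Let $\psi\colon(0,\infty)\to\R$ be continuous.
\begin{enumerate}[label=(\alph*)]
\item If $\psi(\rho)=O(\rho^{-n})$ as $\rho\to0$, then $\Bo_\Omega\bigl(s\,\psi(\norm x)\bigr)=0$.
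\item If $\psi(\rho)=O(\rho^{2-n})$ as $\rho\to0$, then $\Bo_\Omega\bigl(\psi(\norm x)\bigr)=\Bo_{\Omega^*}\bigl(\psi(\norm x)\bigr)$.
\end{enumerate}
\end{prop}

\begin{proof}
We also write $\psi$ for the function $\psi(\norm{(\zeta,z)})$ on $\C\times\R^{n-4}$. The growth assumptions make all integrals below absolutely convergent.
\begin{enumerate}[wide=\parindent,label=(\roman*)]
\item By uniqueness, the solution of \eqref{eq:W} on $R_\alpha D$ is $e^{i\alpha}\,W\circ R_{-\alpha}$. A change of variables therefore gives
\begin{equation}\label{eq:rotate}
\Co_{R_\alpha D}\,\varphi=e^{i\alpha}\,\Co_D(\varphi\circ R_\alpha).
\end{equation}
Take $\alpha=2\pi/k$, so that $R_\alpha D=D$. Then
\[
\Co_D(\zeta^l\psi)=e^{2\pi i(1+l)/k}\,\Co_D(\zeta^l\psi),\qquad
\Co_D(\bar\zeta^{\,l}\psi)=e^{2\pi i(1-l)/k}\,\Co_D(\bar\zeta^{\,l}\psi).
\]
Hence $\Co_D(\zeta^l\psi)=0$ unless $k$ divides $l+1$, and $\Co_D(\bar\zeta^{\,l}\psi)=0$ unless $k$ divides $l-1$.

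\item We apply Lemma~\ref{lem:profile} to $\varphi=s\psi$ and use $rs=(\zeta^2-\bar\zeta^{\,2})/(4i)$. This gives
\[
\Bo_\Omega\bigl(s\,\psi(\norm x)\bigr)=2\pi\Im\frac{\Co_D(\zeta^2\psi)-\Co_D(\bar\zeta^{\,2}\psi)}{4i}.
\]
Since $k$ divides neither $3$ nor $1$, both terms vanish by (i). This proves (a).

\item Next we take $\varphi=\psi$ and use $r=(\zeta-\bar\zeta)/(2i)$. Since $k$ does not divide $2$, we have $\Co_D(\zeta\psi)=0$, and so
\[
\Bo_\Omega\bigl(\psi(\norm x)\bigr)=\pi\Re\Co_D(\bar\zeta\psi).
\]
The same formula holds for $\Omega^*$ and $D^*$. Finally, \eqref{eq:rotate} with $\alpha=\pi/k$ shows that $\Co_{D^*}(\bar\zeta\psi)=\Co_D(\bar\zeta\psi)$. This proves (b).\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hot}]
Let $\varepsilon\in(0,1)$ be so small that $\Omega$ is strictly convex. It is the body of revolution of the $k$-fold profile
\[
D=\set{\rho\,(\zeta,z)\;\middle|\;\abs\zeta^2+\norm z^2=1,\ 0\leq\rho<1+\varepsilon\Re\zeta^k}.
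\]

(a) The domain $\Omega$ is invariant under $(y,s,z)\mapsto(-y,s,-z)$. Hence $\nabla_yw(0)=0$ and $\nabla_zw(0)=0$. By Lemma~\ref{lem:bp},
\[
\partial_sw(0)=\Bo_\Omega\bigl(s\,\psi(\norm x)\bigr)\quad\text{with}\quad\psi(\rho)=-G'(\rho)/\rho=O(\rho^{-n}),
\]
and this vanishes by Proposition~\ref{prop:key}(a). Thus $\nabla w(0)=0$ for every $\lambda>0$. Lemma~\ref{lem:standard}(b) and the injectivity of the Laplace transform give $\nabla u(0,t)=0$ for every $t>0$. By Lemma~\ref{lem:standard}(a), the origin is the hot spot at all times.

(b) An isometry that preserves $\Omega$ also preserves $u$. It therefore fixes the unique hot spot $0$ and is an orthogonal map. Consequently it preserves the set of directions in which $\partial\Omega$ is farthest from the origin, namely
\[
M\coloneqq\set{\theta\in\Sp^{n-1}\mid T_k(\theta)=1}=\set{(y,s,0)\mid(s+i\norm y)^k=1}.
\]
Since $k$ is odd, $1$ is the only real $k$-th root of unity. Hence $M$ is the disjoint union of the point $e_4$ and $(k-1)/2$ two-dimensional spheres. As the only isolated point of $M$, the vector $e_4$ is fixed.
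\end{proof}

\subsection{Convex domains with equal heat content}\label{sec:content}

Let $n\geq4$ and $m\coloneqq\lfloor n/4\rfloor$. For $x\in\R^n$ and $1\leq j\leq m$ we write $x^{(j)}\coloneqq(x_{4j-3},\dots,x_{4j})$. We fix numbers $1\leq a_1<\dots<a_m\leq2$ and define
\[
h_\delta(x)\coloneqq\sum_{j=1}^m\delta_j\,a_j\,T_4(x^{(j)}),\qquad\delta\in\set{-1,1}^m .
\]

\begin{theorem}\label{thm:content}
For all sufficiently small $\varepsilon>0$, the $2^m$ domains $\Omega(\varepsilon h_\delta)\subset\R^n$ are strictly convex, have real analytic boundary, and have the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every $t>0$, they all have the same heat content and the same temperature $u(0,t)$.
\item No two of them are congruent.
\item No two of them have the same Dirichlet spectrum.
\end{enumerate}
\end{theorem}

\begin{proof}
\begin{enumerate}[wide=\parindent,label=(\roman*)]
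\item For (a) it suffices to change one sign $\delta_j$ at a time. Write $x^{(j)}=(y,s)$ and collect the other coordinates in $z$. Then $h_\delta=\delta_ja_jT_4(y,s)+g(z)$ with a polynomial $g$. So $\Omega(\varepsilon h_\delta)$ is the body of revolution of the $4$-fold profile
\[
D=\set{\rho\,(\zeta,z)\;\middle|\;\abs\zeta^2+\norm z^2=1,\ 0\leq\rho<1+\varepsilon\bigl(\delta_ja_j\Re\zeta^4+g(z)\bigr)}.
\]
The profile $D^*=R_{\pi/4}D$ is given by the same formula with $-\delta_j$ in place of $\delta_j$. We apply Proposition~\ref{prop:key}(b) with $\psi=1$ and with $\psi=G$. By Lemma~\ref{lem:bp}, the two domains have the same values of $\int w\,dx$ and of $w(0)$ for every $\lambda>0$. Lemma~\ref{lem:standard}(b) now gives (a).

\item Let $A_\delta$ be the symmetric matrix defined by $\Delta h_\delta(x)=\scp{A_\delta x,x}$. In $\R^4$ we have $\Delta T_4=8\norm y^2-24s^2$. Hence $A_\delta$ has trace zero, and its nonzero eigenvalues are $8\delta_ja_j$ (three times each) and $-24\delta_ja_j$ (once each). The eigenvalues with modulus in $[8,16]$ are exactly the numbers $8\delta_ja_j$. Since the $a_j$ are distinct, the spectrum of $A_\delta$ determines $\delta$.

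\item All the domains are centrally symmetric about the origin. A congruence between $\Omega(\varepsilon h_\delta)$ and $\Omega(\varepsilon h_{\delta'})$ is therefore an orthogonal map. It carries $h_\delta$ to $h_{\delta'}$ on the sphere and, by homogeneity, on $\R^n$. Then $A_\delta$ and $A_{\delta'}$ are conjugate, and $\delta=\delta'$ by (ii). This proves (b).

\item The second Dirichlet eigenvalue $\Lambda$ of the unit ball has multiplicity $n$. Its eigenspace has an orthonormal basis with Neumann traces $c\,\theta_1,\dots,c\,\theta_n$, where $c\neq0$. We use the Hadamard--Rellich formula for multiple eigenvalues, see \cite{Rel69} and \cite[Section~2.5]{Hen06}. It states that the Dirichlet eigenvalues of $\Omega(\varepsilon h)$ with indices $2,\dots,n+1$ are $\Lambda-\varepsilon c^2\mu_l+o(\varepsilon)$, where $\mu_1,\dots,\mu_n$ are the eigenvalues of the matrix
\[
\int_{\Sp^{n-1}}h(\theta)\,\theta\theta^{\mathsf T}\,d\sigma(\theta).
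\]
The polynomial $h_\delta-\norm x^2\scp{A_\delta x,x}/(2n+8)$ is harmonic and homogeneous of degree four. On the sphere it is therefore orthogonal to all quadratic polynomials. Since $A_\delta$ has trace zero, we get
\[
\int_{\Sp^{n-1}}h_\delta(\theta)\,\theta\theta^{\mathsf T}\,d\sigma(\theta)=\frac{\sigma(\Sp^{n-1})}{n(n+2)(n+4)}\,A_\delta .
\]
Together with (ii), this proves (c) for small $\varepsilon$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Rigidity for surfaces of revolution in three dimensions}\label{sec:three}

For $n=4$, Theorem~\ref{thm:hot} perturbs the sphere by a polynomial in one coordinate. In $\R^3$, the back-projection formula rules out counterexamples of this form.

\begin{theorem}\label{thm:three}
Let $p$ be a real polynomial and $h(\theta)=p(\theta_3)$ for $\theta\in\Sp^2$. Suppose that the origin is a stationary hot spot of $\Omega(\varepsilon h)\subset\R^3$ for a sequence of values $\varepsilon\searrow0$. Then $p$ is even, so that these domains are centrally symmetric.
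\end{theorem}

We need the solution of the polynomial moment problem by Pakovich and Muzychuk \cite{PakMuz09}. It says the following. Let $p$ and $q$ be nonconstant polynomials with $\int_{-1}^1p^lq'\,ds=0$ for all $l\geq0$. Then there are finitely many complex polynomials $p_j,q_j,g_j$ such that
\begin{equation}\label{eq:PM}
q=\sum_jq_j\circ g_j,\qquad p=p_j\circ g_j,\qquad g_j(-1)=g_j(1).
\end{equation}
The moment conditions come from the limit $\lambda\to\infty$, which is also the basis of the results in \cite{MagSak04,MagSak08}.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Fix $\tau>0$ and put $\Omega=\Omega(\varepsilon h)$, $\mu=\tau/\varepsilon$ and $\lambda=\mu^2$. All limits are taken along the given sequence.
\begin{enumerate}[wide=\parindent,label=(\roman*)]
\item We first estimate the Neumann trace. The function $v=1-\lambda w$ satisfies $\Delta v=\mu^2v$ in $\Omega$ and $v=1$ on $\partial\Omega$. In particular $v\leq1$. Let $\xi\in\partial\Omega$. By convexity and the maximum principle, $v(x)\geq e^{\mu\scp{\nu(\xi),x-\xi}}$, with equality at $\xi$. Hence $\nd v(\xi)\leq\mu$.

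For small $\varepsilon$, there is a ball of radius $1/2$ in $\Omega$ whose boundary contains $\xi$. In this ball $v\leq\sinh(\mu\rho)/(2\rho\sinh(\mu/2))$, where $\rho$ is the distance to its center, again with equality at $\xi$. Hence $\nd v(\xi)\geq\mu\coth(\mu/2)-2\geq\mu-2$. It follows that $\mu\,\nd w\to-1$ uniformly on $\partial\Omega$.

\item For $n=3$ we have $G(\rho)=e^{-\mu\rho}/(4\pi\rho)$ and $-G'(\rho)=(\mu+1/\rho)G(\rho)$. We apply the divergence theorem to the volume term in the last formula of \eqref{eq:bp} and obtain
\[
0=\nabla w(0)=\int_{\partial\Omega}G(\norm x)\Bigl[\Bigl(\mu+\frac1{\norm x}\Bigr)\nd w(x)\,\frac x{\norm x}-\nu(x)\Bigr]d\sigma(x).
\]
Write $x=(1+\varepsilon h(\theta))\theta$. By (i), the bracket tends to $-2\theta$ uniformly. Also $4\pi e^{\mu}G(\norm x)\to e^{-\tau h(\theta)}$ uniformly, and the Jacobian of the parametrization tends to $1$. Therefore $\int_{\Sp^2}e^{-\tau h(\theta)}\theta\,d\sigma(\theta)=0$.

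The third component of this identity reads $\int_{-1}^1e^{-\tau p(s)}s\,ds=0$. It holds for all $\tau>0$, and the left side is entire in $\tau$. Hence $\int_{-1}^1p(s)^l\,s\,ds=0$ for all $l\geq0$.

\item We may assume that $N\coloneqq\deg p\geq1$. Then \eqref{eq:PM} holds with $q(s)=s^2$. Put $d_j=\deg g_j$. Near $s=\infty$, choose a holomorphic coordinate $\eta=bs+O(1)$, $b\neq0$, with $p(s)=\eta^N$. In the same way write $p_j=\eta_j^{N/d_j}$, where $\eta_j$ is invertible near infinity. From $p=p_j\circ g_j$ we see that $\eta_j\circ g_j$ is a constant multiple of $\eta^{d_j}$. Hence $g_j$, and with it $q_j\circ g_j$, is a Laurent series in $\eta^{d_j}$.

The Laurent series of $s^2$ contains the term $b^{-2}\eta^2$. So some $d_j$ divides $2$. The condition $g_j(-1)=g_j(1)$ excludes $d_j=1$, and for $d_j=2$ it says that $g_j$ is even. Thus $p=p_j\circ g_j$ is even.\qedhere
\end{enumerate}
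\end{proof}

\section{Explicit examples}\label{sec:examples}

\subsection{Polygonal profiles}

Let $n=4$, and let $P\subset\C$ be an open regular $k$-gon, $k\geq4$, that is centered at the origin and symmetric about the real axis. Write $P=\set{\ell_1<1,\dots,\ell_k<1}$ with real linear forms $\ell_j$. For $N>\log k$, the sets
\[
P_N\coloneqq\Bigl\{\zeta\in\C\Bigm|\sum_{j=1}^ke^{N(\ell_j(\zeta)-1)}<1\Bigr\}
\]
are convex $k$-fold profiles, and they increase to $P$. Their bodies of revolution are convex and increase to $\Pi^{-1}(P)$. The corresponding solutions of \eqref{eq:heat} increase to the solution on $\Pi^{-1}(P)$. Their heat contents converge by monotone convergence, and their gradients at the origin converge by interior estimates.

The proofs of Theorems~\ref{thm:hot}(a) and \ref{thm:content}(a) apply to each $P_N$. Passing to the limit, we find that the origin is a stationary hot spot of $\Pi^{-1}(P)$, and that $\Pi^{-1}(P)$ and $\Pi^{-1}(R_{\pi/k}P)$ have the same heat content.

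For the pentagon whose vertices are the fifth roots of unity, the proof of Theorem~\ref{thm:hot}(b) applies without change. Its body of revolution in $\R^4$ is therefore a counterexample to the conjecture as well.

\subsection{The cylinder and the double cone}

The square $P=(-1,1)^2$ and its rotation by $\pi/4$ give the domains
\[
Z=\set{(y,s)\in\R^4\mid\norm y<1,\ \abs s<1},\qquad
Z^*=\bigl\{(y,s)\in\R^4\bigm|\norm y+\abs s<\sqrt2\bigr\}.
\]
Separation of variables in the cylinder $Z$ then yields a formula for the double cone $Z^*$ too:
\[
Q_{Z^*}(t)=Q_Z(t)=\frac{128}{\pi^3}\sum_{j\geq1}\ \sum_{\substack{l\geq1\\ l\text{ odd}}}\frac{e^{-\pi^2(j^2+l^2/4)t}}{j^2l^2}.
\]
This identity can be checked independently at both ends of the time axis. The short time behavior is governed by volume and surface area, which equal $8\pi/3$ and $32\pi/3$ for both bodies. The long time behavior is governed by the first Dirichlet eigenvalue, which is $5\pi^2/4$ for $Z$. With $\alpha=(\norm y+s)/\sqrt2$ and $\beta=(\norm y-s)/\sqrt2$, the function
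\[
\frac1{\norm y}\Bigl(\sin(\pi\alpha)\cos\frac{\pi\beta}2+\cos\frac{\pi\alpha}2\,\sin(\pi\beta)\Bigr)
\]
is a positive Dirichlet eigenfunction of $Z^*$ with the same eigenvalue.

\section{Conclusion and Outlook}

In every dimension $n\geq4$, a stationary hot spot does not force an essential symmetry, and the heat content does not determine a domain. Both failures occur among strictly convex domains with analytic boundary arbitrarily close to a ball. Both come from rotations of the profile that act on the back-projection of the Neumann trace but not on the domain.

We have not decided either problem for $n=2$ or $n=3$. Theorem~\ref{thm:three} excludes only the direct analogue of our construction. In addition, all our examples are invariant under a copy of $O(3)$. It remains open whether a convex domain with no symmetry at all can have a stationary hot spot.

\end{document}
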